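\documentclass[12pt]{article}
\usepackage{amssymb, amsfonts, amsmath, amsthm}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\tA}{\widetilde{A}}
\newcommand{\tZ}{\widetilde{Z}}
\newcommand{\Oq}{\mathcal{O}_q}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\theoremstyle{plain}
\newtheorem*{Thm*}{Theorem}
\newtheorem*{Cor*}{Corollary}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
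\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\begin{document}
\title{The De Concini-Kac-Procesi conjecture\\ for all quantum algebras of toric type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the divisibility conjectured by De Concini, Kac and Procesi for quantum groups is a general property of quantum algebras (Corollary \ref{conj}):
\begin{Cor*}
Let $A$ be an algebra of toric type that satisfies a polynomial identity at infinitely many roots of unity. At any such root whose order $l$ is prime to an explicit integer $N$, every irreducible module over a symplectic leaf of dimension $2d$ has dimension divisible by $l^d$.
\end{Cor*}
The algebras of toric type include all PBW algebras whose generators $q$-commute up to lower terms, and the quantum character varieties of all simply connected semisimple groups. We also determine when such an algebra is finite over its center at almost all roots of unity.
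\end{abstract}

\section{Introduction}
De Concini, Kac and Procesi \cite{CKP1} conjectured that an irreducible $U_q(\g)$-module at an $l$-th root of unity has dimension divisible by $l^d$, where $2d$ is the dimension of the symplectic leaf through its central character. We prove that this rule does not depend on Lie theory.

Say that an algebra $A$ over $\C[q^{\pm1}]$ is \emph{of toric type} if it has a filtration such that $\gr A$ is the algebra of lattice points of a rational cone $C$, with monomials commuting by the rule $x^\mu x^\nu=q^{\la\mu,\nu\ra}x^\nu x^\mu$. The cone and the form determine a positive integer $N$, defined in \S\ref{toric}. Our main conclusion is Corollary \ref{conj}:

\begin{Cor*}
Let $A$ be of toric type, and suppose that $A_\zeta$ satisfies a polynomial identity for infinitely many roots of unity $\zeta$. Let $\zeta$ be one of them, of order $l$ prime to $N$. Then every irreducible $A_\zeta$-module over a symplectic leaf of dimension $2d$ has dimension divisible by $l^d$.
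\end{Cor*}

It comes from a statement with no restriction on the order (Theorem \ref{main}):

\begin{Thm*}
Let $A$ and $\zeta$ be as above, with $l$ arbitrary. Let $V$ be an irreducible $A_\zeta$-module over a leaf of dimension $2d$. Then $C$ has a face on whose lattice the form $\la\,,\ra$ has rank $2d$ and elementary divisors $m_1,\dots,m_d$ such that
\[
\prod_{i=1}^d \frac{l}{\gcd(l,m_i)}\quad\text{divides}\quad \dim V .
\]
\end{Thm*}

No Frobenius map is assumed. The large center is produced by a second result (Theorem \ref{center}):

\begin{Thm*}
Let $A$ be of toric type. Either $A_\zeta$ satisfies a polynomial identity for only finitely many roots of unity $\zeta$, or $A_\zeta$ is finite over its center for all but finitely many of them. If $\la\,,\ra$ is nondegenerate, the second alternative holds.
\end{Thm*}

As an application we prove the divisibility for the quantum character variety of any simply connected semisimple group and any punctured surface of negative Euler characteristic, at every point of the classical character variety (Corollary \ref{charvar}).

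The proof takes place in characteristic zero. Hamiltonian flows move $V$ to the generic point of a Poisson subvariety. Sending this point to infinity degenerates $V$ to a module over the quantum torus of a face of $C$. The difficulty is that the rank of a Poisson bracket can drop in a degeneration. We show that here it never does. The polynomial identities force $A$ to be a quantum torus formally at infinity, and this yields log-canonical coordinates along every face.

Earlier work treats one family of algebras at a time. For $U_q(\g)$, the leaves of maximal dimension were handled in \cite{CKP2}, unipotent classes by Kremnizer \cite{K}, and all classes, under restrictions on $l$, by Sevostyanov \cite{S}. That case of our corollary is therefore not claimed as new, and we do not try to optimize $N$ for it. Panov \cite{P} proved that the dimension is exactly $l^d$ for a class of quantum solvable algebras. For skein algebras and quantum character varieties, generic modules and Azumaya loci are studied in \cite{FKL,GJS,BFR}. In characteristic $p$ the corresponding statement is Premet's theorem \cite{Pr}, which has deformation-theoretic proofs and extensions \cite{PS,T}.

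Several of our tools are borrowed. Degeneration to a $q$-commutative algebra comes from \cite{CK,CKP2}, and transport of modules along Hamiltonian flows from \cite{CKP1,CL,BG}. Section \ref{formal} follows the pattern of the Poincar\'e-Dulac normal form. Deformations of $q$-symmetric algebras are analyzed by weights in \cite{MPS}, and the effect of a polynomial identity on a deformation is studied in \cite{E}. The degeneration in Section \ref{graphs} is a quantum version of one found by Manon \cite{M}.

\section{Quantum algebras}
\subsection{Conventions}
The base ring $R$ is $\C[q^{\pm1}]$ or its localization at one nonzero element. A root of unity $\zeta$ is always a point of $\Spec R$, and $l\geq1$ denotes its order. For an $R$-module $X$ and a commutative $R$-algebra $B$ we write $X_B=X\otimes_RB$ and $X_\zeta=X/(q-\zeta)X$. An algebra is called PI if it satisfies a polynomial identity.

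\subsection{Toric data}\label{toric}
Let $\Lambda$ be a lattice with basis $e_1,\dots,e_n$ and an alternating form $\la\,,\ra$ with values in $\Z$. The quantum torus $T$ is the $R$-algebra with generators $x_i^{\pm1}$ and relations $x_ix_j=q^{\la e_i,e_j\ra}x_jx_i$. The ordered monomials $x^\mu$, $\mu\in\Lambda$, form a basis. We call $\mu$ the weight of $x^\mu$.

Let $C\subset\Lambda\otimes\R$ be a rational polyhedral cone with nonempty interior. It may contain lines. Put
\[
M=C\cap\Lambda,\qquad S=\bigoplus_{\mu\in M}Rx^\mu\subset T .
\]
We identify each facet of $C$ with the primitive linear form $\eta:\Lambda\to\Z$ that vanishes on it and is nonnegative on $C$. We grade $S$ by a linear form $\deg:\Lambda\to\Z$ that is nonnegative on $C$.

Set
\[
\Lambda_0=\{\nu:\la\nu,\Lambda\ra=0\},\qquad
\Lambda_\zeta=\{\nu:\la\nu,\Lambda\ra\subset l\Z\}.
\]
The centers $Z(T_\zeta)$ and $Z(S_\zeta)$ are spanned by the monomials with weights in $\Lambda_\zeta$ and $M\cap\Lambda_\zeta$ respectively. The algebra $Z(S_\zeta)$ is finitely generated, and $S_\zeta$ is a finite module over it.

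Let $\sigma$ be a face of $C$, possibly $C$ itself. Let $2d(\sigma)$ be the rank of $\la\,,\ra$ on $\Lambda\cap\R\sigma$. In a suitable basis of this lattice the form is the sum of a zero block and $d(\sigma)$ blocks
$\left(\begin{smallmatrix}0&m_i\\-m_i&0\end{smallmatrix}\right)$,
where the elementary divisors $m_i=m_i(\sigma)$ are positive and $m_1\mid m_2\mid\cdots$. Define
\begin{equation}
N=\operatorname{lcm}_\sigma\ m_1(\sigma)\cdots m_{d(\sigma)}(\sigma).
\end{equation}
When $C=\R_{\geq0}^n$, this number divides the least common multiple of the nonzero Pfaffians of the principal submatrices of $(\la e_i,e_j\ra)$.

\subsection{Algebras of toric type}
\begin{defi}
An $R$-algebra $A$ is \emph{of toric type} if it has an exhaustive algebra filtration $0=F_{-1}\subset F_0\subset F_1\subset\cdots$ by $R$-submodules such that $\gr A\cong S$ as graded $R$-algebras, for some data as in \S\ref{toric}.
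\end{defi}

Such an algebra is finitely generated and free over $R$, and $\gr A_\zeta=S_\zeta$. In particular $A_\zeta$ is a domain. We write $\tA=\bigoplus_kF_kt^k\subset A[t]$ for the Rees algebra, so that $\tA/t\tA=S$.

\begin{Rem}\label{lex}
It is enough to have a filtration indexed by $\N^r$ with the lexicographic order, where $S$ is graded by linear forms $\deg_1,\dots,\deg_r$ that are nonnegative on $C$. Indeed, lift finitely many monomial generators of $S$ to $A$. For each $\mu\in M$ choose a word $y_\mu$ of weight $\mu$ in these lifts. The $y_\mu$ form a basis of $A$. Each of the finitely many defining relations of $S$ lifts to $A$ with finitely many lower terms $y_\mu$. These terms remain lower for $\deg=\sum_i c^{r-i}\deg_i$ if $c\gg0$. Filter $A$ by giving the generators these degrees. Then $S\to\gr A$ is surjective, so $F_k$ is spanned by the $y_\mu$ with $\deg\mu\leq k$. Since the $y_\mu$ are independent, $S\cong \gr A$.
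\end{Rem}

\subsection{Specializations and symplectic leaves}\label{poisson}
Let $A$ be any flat $R$-algebra, let $Z$ be the center of $A_\zeta$, and put $h=q/\zeta-1$. If $\hat z\in A$ lifts $z\in Z$, then $h^{-1}[\hat z,-]$ induces a derivation $\partial_z$ of $A_\zeta$. The formula $\{z,z'\}=\partial_z(z')$ defines a Poisson bracket on $Z$ that does not depend on the lifts \cite{BG}. For the quantum torus it is
\begin{equation}\label{logcan}
\{x^\lambda,x^\mu\}=\la\lambda,\mu\ra x^\lambda x^\mu,\qquad \lambda,\mu\in\Lambda_\zeta .
\end{equation}

Suppose that $Z$ is finitely generated and that $A_\zeta$ is finite over it. The \emph{rank} of a prime $\p\subset Z$ is the largest rank over $\Frac(Z/\p)$ of a matrix $(\{z_i,z_j\})$ with $z_i\in Z$. The rank of a maximal ideal is the dimension of the symplectic leaf through it. An irreducible $A_\zeta$-module is finite dimensional and has a central character, and we say that it lies over the leaf through that character. Replacing $Z$ by a Poisson subalgebra can only lower the rank. So divisibility for the leaves of $Z$ implies divisibility for the leaves of any Poisson subalgebra.

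\subsection{First examples}
An algebra with a PBW basis and relations
\[
y_iy_j=q^{\la e_i,e_j\ra}y_jy_i+\text{lower terms}
\]
is of toric type, with $C=\R^n_{\geq0}$. Invertible generators of degree zero are allowed and contribute factors $\R$ to $C$. By \cite{CK} and Remark \ref{lex}, this covers $U_q(\g)$. The leaves of its $l$-center have the dimensions of the corresponding conjugacy classes \cite{CKP1}.

Another source is a subalgebra $A\subset T$ with a basis of elements $x^\mu+(\text{terms of lower degree})$, $\mu\in M$. Then $A$ is of toric type, and $A_\zeta\subset T_\zeta$ is PI for every root of unity.

\section{Quantum character varieties}\label{graphs}
This section is used only in Corollary \ref{charvar}.

\subsection{Graph algebras}
Let $G$ be a simply connected semisimple group with weight lattice $P$. Fix $D\geq1$ with $D(P,P)\subset\Z$. Let $U$ be Lusztig's form of the quantum group over $R=\C[q^{\pm1}]$, with quantum parameter $q^D$. Integrable $U$-modules form a braided category. We regard the coordinate algebra $\Oq$ as an algebra in the category of $U\otimes U$-modules, using the braiding to reverse the coproduct for one of the two regular actions.

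Let $\Gamma$ be a finite graph with edge set $E$ and a linear order on the half-edges at each vertex. The algebra $\Oq^{\otimes E}$ carries one action of $U$ for each half-edge. At each vertex we combine these actions by the tensor product functor, which the braiding makes monoidal. The result is the \emph{graph algebra} $\cL$, with one action of $U$ for each vertex. Its product is that of $\Oq^{\otimes E}$ preceded by one $\cR$-matrix for each pair of half-edges $a<b$ at a common vertex. This $\cR$-matrix acts on slot $b$ of the first factor and slot $a$ of the second.

Let $\cM\subset\cL$ be the subalgebra of invariants. These algebras were introduced in \cite{AGS,BR}; see also \cite{BBJ}. At $q=1$ they become $\C[G^E]$ and the algebra of functions on the $G$-character variety of the punctured surface obtained by thickening $\Gamma$. The bracket of \S\ref{poisson} at $q=1$ is a nonzero multiple of the Fock-Rosly bracket \cite{FR}. Every connected oriented punctured surface of negative Euler characteristic comes from a trivalent graph.

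Write $\nabla(\lambda)$ for the dual Weyl module, $\lambda^*=-w_0\lambda$, and $\hgt$ for the pairing with the sum of the positive coroots. We use the following known facts, all over $R$.
\begin{enumerate}
\item[(1)] $\Oq$ has an algebra filtration by submodules, indexed by $\hgt\lambda$, with associated graded $\bigoplus_\lambda\nabla(\lambda^*)\otimes\nabla(\lambda)$. Up to units, the induced product is the Cartan product in each slot \cite[Ch.~29]{Lu}.
\item[(2)] The dual canonical basis of the algebra $\bigoplus_\lambda\nabla(\lambda)$ is indexed by the lattice points $(\lambda,s)$ of a rational polyhedral cone, where $s$ is the string parameter. The weight is linear in $(\lambda,s)$ \cite{Li}. The product of two basis elements is a power of $q$ times the element indexed by the sum, plus terms with lexicographically smaller $s$ \cite{Ca}.
\item[(3)] A tensor product of dual Weyl modules has a filtration by dual Weyl modules, so its $H^1$ in the category of integrable modules vanishes \cite[Ch.~27]{Lu}.
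\item[(4)] Project an invariant in $\nabla(\lambda)\otimes\nabla(\mu)\otimes\nabla(\nu)$ to the highest weight line in one outer slot and the lowest weight line in the other. This identifies the invariants with the span of a subset of the dual canonical basis of $\nabla(\mu)$ (see \cite[\S23.3]{Lu} and \cite{BZ}). The tuples $(\lambda,\mu,\nu,s)$ that occur are the lattice points of a rational polyhedral cone \cite[Theorem 2.3]{BZ}.
\end{enumerate}

\begin{Prop}\label{graphtoric}
The algebra $\cL$ is of toric type. If $\Gamma$ is trivalent, so is $\cM$.
\end{Prop}
\begin{proof}
Number the half-edges so that those at each vertex are consecutive and in the given order. Filter $\cL$ first by $\deg_1=\sum_{e\in E}\hgt\lambda_e$, using (1). The $\cR$-matrices preserve this filtration.

Each $\cR$-matrix is a diagonal power of $q$ plus terms that transfer a nonzero sum of positive roots between two slots $a<b$. The direction of transfer is the same for all pairs. So for one choice of sign all these terms lower
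\[
\deg_2=\pm\sum_a a\,\hgt(\wt_a)+c\,\deg_1,
\]
where $\wt_a$ is the weight in slot $a$, and $c$ is large enough to make $\deg_2$ nonnegative. Filter next by $\deg_2$, and then by the string parameters of all slots.

By (2), the associated graded algebra has a basis indexed by the lattice points of a rational cone, and basis elements multiply by adding indices, up to units. The commutation factors are units of $\C[q^{\pm1}]$ equal to $1$ at $q=1$, so they are powers of $q$. Now apply Remark \ref{lex}.

Give $\cM$ the induced filtration. By (3), taking invariants commutes with taking the associated graded for $\deg_1$. In an invariant, the weights $\wt_a,\wt_{a+1},\wt_{a+2}$ at a trivalent vertex add up to zero. They therefore contribute $\pm\hgt(\wt_{a+2}-\wt_a)$ to $\deg_2$. For fixed highest weights this is largest exactly on the component described in (4). Hence $\gr\cM$ is spanned by the basis elements of $\gr\cL$ that satisfy the conditions of (4) at each vertex. Their indices are the lattice points of a rational cone. We take for $\Lambda$ the group they generate.
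\end{proof}

\subsection{Graph algebras at a root of unity}
The next lemma is a standard $\cR$-matrix computation; compare \cite{CL,GJS,BFR}.

\begin{Lem}\label{frob}
Let $l$ be prime to $6D$. Then $\cL_\zeta$ and $\cM_\zeta$ are PI. The quantum Frobenius map embeds $\cL_1$ and $\cM_1$ in their respective centers, and the bracket of \S\ref{poisson} restricts to $l^2$ times the bracket at $q=1$.
\end{Lem}
\begin{proof}
The opposite product of the coordinate algebra is obtained from its product by $\cR$-matrices. So for $f,g\in\cL$, both $fg$ and $gf$ are computed by applying a product of operators $\cR^{\pm1}$ to $f\otimes g$ and then using the ordinary product of the coordinate algebras. Each operator has one leg on $f$ and one on $g$. It is a product of the diagonal factor $q^{D(\wt,\wt)}$ and of factors
\[
\sum_{a\geq0}c_a\,E_\beta^{(a)}\otimes F_\beta^{(a)},\qquad
c_a=q_\beta^{a(a-1)/2}\prod_{j=1}^a(q_\beta^j-q_\beta^{-j}),
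\]
where $\beta$ is a positive root and $q_\beta=q^{D(\beta,\beta)/2}$, or it is the inverse of such a product. The coefficient $c_a$ is divisible by $h^{\lfloor a/l\rfloor}$. On a Frobenius pullback the weights lie in $lP$, and the $a$-th divided powers vanish unless $l\mid a$.

It follows that $\cR$ acts as the identity at $\zeta$ when one factor is a Frobenius pullback. So $\cL_1=\C[G^E]$ is central in $\cL_\zeta$ and acts as in the untwisted algebra. By \cite{CL}, $\cL_\zeta$ is finite over it.

Now let both $f$ and $g$ lift Frobenius pullbacks. Modulo $h^2$ only the diagonal factor and the terms $a=0,l$ contribute. We have $c_l\equiv l^2D(\beta,\beta)h$ modulo $h^2$, whereas $c_1\equiv D(\beta,\beta)(q-1)$ modulo $(q-1)^2$. The first order term of the diagonal factor is also multiplied by $l^2$. This gives the statement about brackets.

Finally, by (1) and (3), invariants commute with specialization. So $\cM_\zeta$ is the algebra of invariants in $\cL_\zeta$, and it contains $\cM_1$.
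\end{proof}

\section{The formal quantum torus, the center and its Poisson bracket}\label{formal}
From now on $A$ is an algebra of toric type. We write $Z$ and $\tZ$ for the centers of $A_\zeta$ and $\tA_\zeta$. Thus $\tZ$ is the Rees algebra of $Z$.

\subsection{Frames}
Let $\Sigma\subset\tA/t^k$ be the set of elements whose image in $S$ is a monomial times a unit of $R$. These elements are not zero divisors. They satisfy the Ore conditions modulo $t$ because monomials are normal, and then modulo $t^k$ by induction on the power of $t$. Put
\[
T^{(k)}=\Sigma^{-1}(\tA/t^k).
\]
Localization is exact, so $T^{(k)}$ is free over $R[t]/t^k$ and $T^{(k)}/t=T$. For any commutative $R$-algebra $B$ we have $\tA_B/t^k\subset T_B^{(k)}$, and central elements of the smaller algebra are central in the larger one.

\begin{defi}
A \emph{frame of order $k$} over $B$ is a collection of lifts $X_i\in T_B^{(k)}$ of the $x_i$ such that $X_iX_j=q^{\la e_i,e_j\ra}X_jX_i$. Equivalently, it is a $B[t]$-algebra isomorphism $T_B[t]/t^k\to T_B^{(k)}$ that is the identity modulo $t$. A frame \emph{at $\zeta$} is a frame over $R/(q-\zeta)$.
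\end{defi}

There is always a frame of order $1$. Given a frame of order $k$, lift its elements to $T_B^{(k+1)}$ and write
\begin{equation}
X_iX_j=q^{\la e_i,e_j\ra}\Bigl(1+t^k\sum_\nu c^\nu_{ij}x^\nu\Bigr)X_jX_i .
\end{equation}
The sum is finite and $c^\nu\in\bigwedge^2B^n$. We call $(c^\nu)$ the \emph{obstruction}, and we also view $c^\nu$ as an alternating form on $\Lambda$. Put
\[
\theta_\nu=\bigl(q^{\la e_i,\nu\ra}-1\bigr)_{i=1}^n\in B^n .
\]
Reversing a product of three of the $X_i$ in the two possible ways gives
\begin{equation}\label{cocycle}
\theta_\nu\wedge c^\nu=0 .
\end{equation}
Replacing each $X_i$ by $(1+t^kb_ix^\nu)X_i$ adds $\theta_\nu\wedge b$ to $c^\nu$. Hence the frame extends to order $k+1$ if and only if $c^\nu\in\theta_\nu\wedge B^n$ for all $\nu$. By \eqref{cocycle}, this condition is automatic when $\theta_\nu$ has an invertible entry. So over $\C(q)$ the frame extends if and only if $c^\nu=0$ for all $\nu\in\Lambda_0$. At $\zeta$ it extends if and only if $c^\nu=0$ for all $\nu\in\Lambda_\zeta$.

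\begin{Lem}\label{glue}
Suppose that there are frames of all orders over $\C(q)$ and at $\zeta$. Then there is a compatible system of frames of all orders over the local ring $B=R_{(q-\zeta)}$.
\end{Lem}
\begin{proof}
Over any base, two frames of order $k$ differ by an automorphism $\exp(\sum_{0<i<k}t^i\delta_i)$, where the $\delta_i$ are derivations of the quantum torus. The same formula defines an automorphism modulo $t^{k+1}$. So if some frame of order $k+1$ exists, every frame of order $k$ extends.

Take a frame of order $k$ over $B$. It therefore extends both over $\C(q)$ and at $\zeta$. Thus $c^\nu=0$ for $\nu\in\Lambda_0$, and $h$ divides $c^\nu$ for $\nu\in\Lambda_\zeta$. If $\nu\notin\Lambda_\zeta$, then $\theta_\nu$ has an invertible entry.

It remains to treat $\nu\in\Lambda_\zeta\setminus\Lambda_0$. Write $\theta_\nu=h\theta'$ and $c^\nu=hc'$. Since $q^a-1$ has simple roots for $a\neq0$, the vector $\theta'$ has an invertible entry. By \eqref{cocycle}, $\theta'\wedge c'=0$. So $c'=\theta'\wedge b$ for some $b$, and $c^\nu=\theta_\nu\wedge b$. Hence the frame extends over $B$.
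\end{proof}

\subsection{The center}
\begin{Lem}\label{der}
\begin{enumerate}
\item[(i)] If $S_\zeta$ has a nonzero derivation of weight $\nu$, then $\eta(\nu)\geq-1$ for every facet $\eta$.
\item[(ii)] A derivation of $S_\zeta$ that vanishes on $Z(S_\zeta)$ is inner.
\end{enumerate}
\end{Lem}
\begin{proof}
Derivations of $S_\zeta$ extend to $T_\zeta$. The $\lambda\in M$ with $\eta(\lambda)=0$ generate the group $\ker\eta$, and those with $\eta(\lambda)\leq1$ generate $\Lambda$. If $\eta(\nu)\leq-2$, a derivation of weight $\nu$ kills all the latter monomials $x^\lambda$, because $\lambda+\nu\notin M$. This proves (i).

For (ii) we may assume that the derivation $\delta$ is nonzero and has a single weight $\nu$. Write $\delta(x_i)=b_ix^\nu x_i$. The relations of $T_\zeta$ give $\theta_\nu\wedge b=0$. If $\theta_\nu=0$, then $0=\delta(x_i^l)=lb_ix^\nu x_i^l$, so $\delta=0$. Hence $\theta_\nu\ne0$, the vector $b$ is proportional to it, and $\delta$ is a multiple of $[x^\nu,-]$.

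If $\nu\notin M$, then $\eta(\nu)=-1$ for some $\eta$, by (i). Then $\delta$ kills $x^\nu$ and all $x^\lambda$ with $\eta(\lambda)=0$. These weights generate $\Lambda$, so $\delta=0$, a contradiction. Thus $x^\nu\in S_\zeta$.
\end{proof}

\begin{Lem}\label{obstruction}
Suppose that there is a frame of order $k$ at $\zeta$, with obstruction $(c^\nu)$.
\begin{enumerate}
\item[(i)] Every element of $Z(S_\zeta)$ lifts to a central element of $\tA_\zeta/t^k$.
\item[(ii)] If $c^\nu\neq0$ for some $\nu\in\Lambda_\zeta$, then $\deg\nu=-k$, we have $\eta(\nu)\geq-1$ for every facet $\eta$, and $A_\zeta$ is not PI.
\end{enumerate}
\end{Lem}
\begin{proof}
Call an element of $T_\zeta^{(k+1)}$ \emph{almost central} if it is central modulo $t^k$. The frame shows that any $z,z'\in Z(T_\zeta)$ have almost central lifts $w,w'$. Define $\beta(z,z')\in T_\zeta$ by
\[
[w,w']=t^k\beta(z,z').
\]
Two almost central lifts of $z$ differ by $tw_1+t^ka$ with $w_1$ almost central, and such an element commutes with $w'$. So $\beta$ is a well defined alternating biderivation.

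Apply this to $X_i^l$ and $X_j^l$. In their commutator $c_{ij}^\nu$ is multiplied by $\sum_{a,b=0}^{l-1}\zeta^{\la ae_i+be_j,\nu\ra}$. This sum is $l^2$ if the $i$-th and $j$-th entries of $\theta_\nu$ vanish, and is zero otherwise. In the first case \eqref{cocycle} forces $c^\nu_{ij}=0$ unless $\theta_\nu=0$. A biderivation of $Z(T_\zeta)$ is determined by its values on the $x_i^l$, so
\begin{equation}\label{beta}
\beta(x^\lambda,x^\mu)=\sum_{\nu\in\Lambda_\zeta}c^\nu(\lambda,\mu)\,x^\nu x^\lambda x^\mu,\qquad\lambda,\mu\in\Lambda_\zeta .
\end{equation}

Suppose that (i) holds for $k$. Let $w\in\tA_\zeta$ lift $z\in Z(S_\zeta)$ and be central modulo $t^k$. Then $t^{-k}[w,-]$ induces a derivation $\delta_z$ of $S_\zeta$, whose restriction to $Z(S_\zeta)$ is $\beta(z,-)$.

We prove (i) by induction, the case $k=1$ being trivial. If there is a frame of order $k+1$, then $\beta=0$. By Lemma \ref{der}(ii), $\delta_z=[a,-]$ for some $a\in S_\zeta$. If $\hat a$ lifts $a$, then $w-t^k\hat a$ is central modulo $t^{k+1}$.

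For (ii), note that the center of $\tA_\zeta/t^k$ is graded, so the lifts in (i) of homogeneous elements can be taken homogeneous. Hence $\beta$ lowers the degree by $k$, and \eqref{beta} gives $\deg\nu=-k$.

Fix a facet $\eta$. The radical of the nonzero alternating form $c^\nu$ has codimension at least two. So there is $\lambda\in M\cap\Lambda_\zeta$ with $\eta(\lambda)=0$ and $c^\nu(\lambda,-)\neq0$. By \eqref{beta}, the derivation $\delta_{x^\lambda}$ has a nonzero component of weight $\lambda+\nu$. Lemma \ref{der}(i) gives $\eta(\nu)\geq-1$.

Finally, suppose that the domain $A_\zeta$ is PI. By Posner's theorem, each $a\in A_\zeta$ satisfies a nontrivial relation $\sum z_ja^j=0$ with $z_j\in Z$. Taking the terms of highest degree shows that every monomial in $Z(S_\zeta)$ is algebraic over $\gr Z$. But $\beta(\gr Z,-)=0$, and we are in characteristic zero. So $\beta=0$, contradicting \eqref{beta}.
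\end{proof}

Since $\deg$ is nonnegative on $C$, we can write $\deg=\sum_\eta a_\eta\eta$ with $a_\eta\geq0$. Fix an integer $k_0\geq\sum a_\eta$. It does not depend on $\zeta$, and in Lemma \ref{obstruction}(ii) we must have $k\leq k_0$.

\begin{Prop}\label{onezeta}
The following conditions on a root of unity $\zeta$ are equivalent.
\begin{enumerate}
\item[(a)] $A_\zeta$ is PI.
\item[(b)] There is a frame of order $k_0+1$ at $\zeta$.
\item[(c)] There are frames of all orders at $\zeta$.
\item[(d)] $\gr Z=Z(S_\zeta)$.
\end{enumerate}
If they hold, then $Z$ and $\tZ$ are finitely generated, and $A_\zeta$ and $\tA_\zeta$ are finite modules over them.
\end{Prop}
\begin{proof}
By Lemma \ref{obstruction}(ii), each of (a) and (b) implies (c). Clearly (c) implies (b).

Assume (c). A homogeneous $z\in Z(S_\zeta)$ has, for every $k$, a homogeneous lift $w\in\tA_\zeta$ that is central modulo $t^k$. Let $y$ be one of finitely many homogeneous generators of $\tA_\zeta$. The commutator $[w,y]$ has degree $\deg z+\deg y$ and is divisible by $t^k$. For large $k$ it vanishes, because $\tA_\zeta$ is nonnegatively graded. So $w$ is central, which gives (d).

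By induction on the degree, (d) implies the finiteness statements, and these imply (a).
\end{proof}

\begin{Thm}\label{center}
The following are equivalent for an algebra $A$ of toric type.
\begin{enumerate}
\item[(a)] $A_\zeta$ is PI for infinitely many roots of unity $\zeta$.
\item[(b)] There are frames of all orders over $\C(q)$.
\item[(c)] $A_\zeta$ is finite over its center for all but finitely many roots of unity $\zeta$.
\end{enumerate}
These conditions hold if there is no $\nu\in\Lambda_0$ with $\deg\nu<0$ and $\eta(\nu)\geq-1$ for all facets $\eta$. In particular they hold if $\la\,,\ra$ is nondegenerate.
\end{Thm}
\begin{proof}
A frame over $\C(q)$, together with a choice of lifts, involves finitely many rational functions. It therefore specializes at all but finitely many $\zeta$. Applying this to a frame of order $k_0+1$ and using Proposition \ref{onezeta}, we see that (b) implies (c). Clearly (c) implies (a).

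If (b) fails, some frame over $\C(q)$ has $c^\nu\neq0$ for some $\nu\in\Lambda_0$. Then $c^\nu$ is nonzero at all but finitely many $\zeta$. By Lemma \ref{obstruction}(ii), (a) fails and $\nu$ satisfies the inequalities in the statement.
\end{proof}

\subsection{Log-canonical coordinates along a face}\label{face}
Assume that $A$ satisfies the conditions of Theorem \ref{center} and that $A_\zeta$ is PI. Lemma \ref{glue} gives a $B[t]$-algebra homomorphism $\tA_B\to T_B[[t]]$, where $B=R_{(q-\zeta)}$, which reduces modulo $t$ to the inclusion $S_B\subset T_B$. Reducing modulo $h$ we get embeddings
\begin{equation}\label{embed}
\tA_\zeta\hookrightarrow T_\zeta[[t]],\qquad \tZ\hookrightarrow Z(T_\zeta)[[t]].
\end{equation}
The second one is Poisson for the bracket \eqref{logcan}, because the homomorphism is defined over $B$.

Let $\sigma$ be a face of $C$. Put $C_\sigma=C+\R\sigma$, which is the cone cut out by the facets containing $\sigma$. Choose $f\in\tZ$ lifting a monomial whose weight lies in the relative interior of $\sigma$. Let $Z_\sigma$ be the $t$-adic completion of $\tZ[f^{-1}]$. This is a Poisson algebra over $\C[[t]]$, and $Z_\sigma/t$ is spanned by the $x^\mu$ with $\mu\in C_\sigma\cap\Lambda_\zeta$. Let $\gamma_1,\dots,\gamma_s$ be a basis of $\Lambda_\zeta\cap\R\sigma$.

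\begin{Prop}\label{coords}
There are units $z_1,\dots,z_s\in Z_\sigma$ such that
\[
z_i\equiv x^{\gamma_i}\pmod t,\qquad \{z_i,z_j\}=\la\gamma_i,\gamma_j\ra z_iz_j .
\]
\end{Prop}
\begin{proof}
The map \eqref{embed} extends to a Poisson map $Z_\sigma\to Z(T_\zeta)[[t]]$ that is injective modulo $t$. We regard it as an inclusion. It has the following property:
\begin{equation}\label{star}
\text{if } t^ky+O(t^{k+1})\in Z_\sigma,\ \text{then all weights of $y$ lie in }C_\sigma .
\end{equation}
We are free to compose the inclusion with Poisson automorphisms of $Z(T_\zeta)[[t]]$ that are the identity modulo $t$.

Suppose that for some $k\geq1$ we have elements
\[
z_i=x^{\gamma_i}\bigl(1+t^k\epsilon_i+O(t^{k+1})\bigr)\in Z_\sigma,\qquad\epsilon_i=\sum_\nu a_i(\nu)x^\nu .
\]
For $k=1$ any lifts of the $x^{\gamma_i}$ will do. Multiplying $z_i$ by an element of $1+t^kZ_\sigma$, we arrange that only weights $\nu\notin C_\sigma$ occur in the $\epsilon_i$. We claim that there is a Poisson derivation $\xi$ of $Z(T_\zeta)$ with $\xi(x^{\gamma_i})=\epsilon_ix^{\gamma_i}$ for all $i$. We construct its component of each weight $\nu\notin C_\sigma$.

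\emph{Case 1: $\la\gamma_i,\nu\ra\neq0$ for some $i$.} The element $\{z_i,z_j\}/(z_iz_j)-\la\gamma_i,\gamma_j\ra$ of $Z_\sigma$ equals
\[
t^k\sum_\mu\bigl(\la\gamma_i,\mu\ra a_j(\mu)-\la\gamma_j,\mu\ra a_i(\mu)\bigr)x^\mu+O(t^{k+1}).
\]
By \eqref{star}, the vector $(a_i(\nu))_i$ is proportional to $(\la\gamma_i,\nu\ra)_i$. So a multiple of $\{x^\nu,-\}$ works.

\emph{Case 2: $\nu\in\Lambda_0$.} Choose a linear form $a:\Lambda\to\C$ with $a(\gamma_i)=a_i(\nu)$. By \eqref{logcan}, the map $x^\mu\mapsto a(\mu)x^\nu x^\mu$ is a Poisson derivation, and it has the required values.

\emph{Case 3: $\la\gamma_i,\nu\ra=0$ for all $i$, but $\nu\notin\Lambda_0$.} We show that all $a_i(\nu)$ vanish. Choose a facet $\eta$ containing $\sigma$ with $\eta(\nu)<0$. This facet and $\nu$ span $\Lambda\otimes\R$, and $\la\nu,\nu\ra=0$. So there is $\lambda\in M\cap\Lambda_\zeta$ with $\eta(\lambda)=0$ and $\la\nu,\lambda\ra\neq0$. Note that $\lambda+\nu\notin C_\sigma$.

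Fix $i$. The operator $H=z_i^{-1}\{z_i,-\}$ preserves $Z_\sigma$, and
\[
H=H_0+t^k\{\epsilon_i,-\}+O(t^{k+1}),\qquad H_0(x^\mu)=\la\gamma_i,\mu\ra x^\mu .
\]
Put $b=\la\gamma_i,\lambda\ra$, and lift $x^\lambda$ to $u\in Z_\sigma$. Modulo $t^k$, the element $u$ is a finite sum of eigenvectors of $H_0$, and $H=H_0$. After applying a suitable polynomial in $H$ to $u$, we may assume that
\[
u=u'+t^ku''+O(t^{k+1}),\qquad H_0u'=bu',\qquad u'\equiv x^\lambda\pmod t .
\]
Then
\[
(H-b)u=t^k\bigl(\{\epsilon_i,x^\lambda\}+(H_0-b)u''\bigr)+O(t^{k+1}).
\]
The operator $H_0-b$ kills $x^{\lambda+\nu}$. So the component of weight $\lambda+\nu$ in the parenthesis is $a_i(\nu)\la\nu,\lambda\ra x^\nu x^\lambda$. By \eqref{star} it vanishes, and $a_i(\nu)=0$.

This proves the claim. After composing the inclusion with $\exp(-t^k\xi)$ we have $z_i\equiv x^{\gamma_i}$ modulo $t^{k+1}$. The required relations then hold modulo $t^{k+1}$, and we can repeat the argument. The $k$-th step changes $z_i\in Z_\sigma$ only by a factor in $1+t^kZ_\sigma$, so the process converges.
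\end{proof}

\section{Dimensions of $A_\zeta$-modules}
\begin{Thm}\label{main}
Let $A$ be an algebra of toric type that is PI at infinitely many roots of unity, and let $\zeta$ be one of them, of order $l$. Let $A'$ be a quotient algebra of $A$ that is flat over $R$, for example $A$ itself. Let $V$ be an irreducible $A'_\zeta$-module over a symplectic leaf of dimension $2d$. Then $C$ has a face $\sigma$ with $d(\sigma)=d$ such that
\begin{equation}\label{divides}
\prod_{i=1}^d\frac{l}{\gcd(l,m_i(\sigma))}\quad\text{divides}\quad\dim V .
\end{equation}
In particular $l^d$ divides $N\dim V$.
\end{Thm}

\begin{Rem}
The factor $N$ cannot be dropped. If $l\mid m$ and $m\neq0$, the quantum torus $xy=q^myx$ is commutative at $\zeta$ and has a leaf of dimension $2$. Nor is it enough to assume the PI property at $\zeta$ alone. The algebra $xy-yx=q^l-1$ has $N=1$, is commutative at $\zeta$, and has a leaf of dimension $2$.
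\end{Rem}

\begin{Cor}\label{conj}
In the situation of Theorem \ref{main}, suppose that $l$ is prime to $N$.
\begin{enumerate}
\item[(i)] The dimension of $V$ is divisible by $l^d$.
\item[(ii)] The largest leaves of $\Spec Z$ have dimension $2d(C)$. The irreducible $A_\zeta$-modules over them have dimension exactly $l^{d(C)}$, and no irreducible $A_\zeta$-module is larger.
\end{enumerate}
\end{Cor}
\begin{proof}
Part (i) is immediate. By the theorem no leaf has dimension greater than $2d(C)$. This value is attained, because the bracket on $\tZ/t=Z(S_\zeta)$ has generic rank $2d(C)$. The algebra $T_\zeta$ is Azumaya of degree $l^{d(C)}$, so it satisfies the standard identity of degree $2l^{d(C)}$. By \eqref{embed}, so do $\tA_\zeta$ and its quotient $A_\zeta$. Hence irreducible modules have dimension at most $l^{d(C)}$. Together with (i), this gives (ii).
\end{proof}

\begin{Cor}\label{charvar}
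Let $G$ be a simply connected semisimple group. Let $A$ be the graph algebra $\cL$ of any graph, or the quantum character variety $\cM$ of a trivalent graph. Then $A_\zeta$ is finite over its center for all but finitely many roots of unity.

Suppose that $l$ is prime to $6DN$. Let $V$ be an irreducible $A_\zeta$-module on which the Frobenius center $A_1$ acts through a point $x\in\Spec A_1$. Then $\dim V$ is divisible by $l^d$, where $2d$ is the dimension of the Fock-Rosly leaf through $x$.
\end{Cor}
\begin{proof}
By Proposition \ref{graphtoric} and Lemma \ref{frob}, both Theorem \ref{center} and Corollary \ref{conj} apply. The last observation of \S\ref{poisson} lets us pass from the full center to $A_1$.
\end{proof}

The proof of the theorem needs two lemmas. We keep its hypotheses, and $Z$ still denotes the center of $A_\zeta$.

\begin{Lem}\label{flow}
Let $r=\dim V$. There exist a Poisson prime $\p\subset Z$ of rank $2d$, a finite extension $L$ of $\Frac(Z/\p)$, and a representation $A_\zeta\to M_r(L)$ in which $Z$ acts by scalars through the natural map $Z\to L$.
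\end{Lem}
\begin{proof}
Let $Z'$ be the center of $A'_\zeta$. The map $Z\to Z'$ is Poisson, and it is finite by Proposition \ref{onezeta}. For $z_1,\dots,z_j\in Z'$ consider the automorphism
\[
\phi=\exp(s_1\partial_{z_1})\cdots\exp(s_j\partial_{z_j})
\]
of $A'_\zeta[[s_1,\dots,s_j]]$. Twisting $V$ by $\phi$ gives a representation of $A'_\zeta$ of rank $r$ over $\C[[s_1,\dots,s_j]]$. The center acts by scalars through $\chi\circ\phi$, where $\chi$ is the central character of $V$.

The kernel $\p'$ of $\chi\circ\phi$ on $Z'$ is prime. Its rank is $2d$, because $\phi$ is a Poisson automorphism of $Z'[[s_1,\dots,s_j]]$. Choose the sequence $z_1,\dots,z_j$ so that $\p'$ is minimal. Appending an element $z$ to the sequence replaces $\p'$ by
\[
\{y\in Z':\partial_z^ay\in\p'\text{ for all }a\geq0\}.
\]
By minimality this is $\p'$, so $\p'$ is Poisson.

The finite dimensional algebra $A'_\zeta\otimes_{Z'}\Frac(Z'/\p')$ has a representation of dimension $r$ over an extension field. By the Nullstellensatz it has one over a finite extension $L$. Let $\p$ be the preimage of $\p'$ in $Z$. The extension $\Frac(Z/\p)\subset\Frac(Z'/\p')$ is finite and separable, so $\p$ also has rank $2d$.
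\end{proof}

Now let $\p\subset Z$ be any Poisson prime, and put $K=\Frac(Z/\p)(t)$. The image of $\tZ$ in $K$ is a finitely generated domain with fraction field $K$. It lies in $(Z/\p)[t]$, so $t$ is not a unit in it. Localize its normalization at a prime of height one containing $t$. This gives a discrete valuation ring $\cV\subset K$, with residue field $\kappa$, and a homomorphism
\begin{equation}\label{limit}
Z(S_\zeta)=\tZ/t\longrightarrow\kappa .
\end{equation}
The field $\kappa$ is finite over the subfield generated by the image. The monomials with nonzero image are those whose weights lie in a certain face $\sigma$ of $C$.

\begin{Lem}\label{rank}
The rank of $\p$ equals $2d(\sigma)$.
\end{Lem}
\begin{proof}
Let $\widehat K$ be the completion of $K$. The ring $\cV$ is a localization of a finitely generated algebra. So every element of $\Der_{\C(t)}K$ maps $\cV$ into $t^{-a}\cV$ for some $a$, and extends continuously to $\widehat K$. Thus the finite dimensional space
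\[
\mathcal D=\widehat K\otimes_K\Der_{\C(t)}K
\]
acts faithfully on $\widehat K$ by continuous derivations. The Poisson bracket is an element of $\bigwedge^2\mathcal D$ whose rank is the rank of $\p$.

The element $f$ of \S\ref{face} is a unit in $\cV$. So the map $\tZ\to\cV$ extends to a continuous Poisson map $Z_\sigma\to\widehat K$. Consider the images of the elements $z_i$ of Proposition \ref{coords}, and let $F$ be the closure of $\C(t,z_1,\dots,z_s)$ in $\widehat K$. The field $F$ is complete and contains $t$, and its residue field contains the image of \eqref{limit}. Hence $\widehat K/F$ has finite ramification index and finite residue degree, and so it is a finite extension.

An element of $\mathcal D$ that kills all $z_i$ kills $F$, and is therefore zero. In other words, the differentials $dz_i$ span $\mathcal D^*$. So the rank of the bracket is the rank of the matrix
\[
\bigl(\{z_i,z_j\}\bigr)=\bigl(\la\gamma_i,\gamma_j\ra z_iz_j\bigr).
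\]
The $z_i$ are units and the $\gamma_i$ span $\R\sigma$, so this rank is $2d(\sigma)$.
\end{proof}

\subsection{Proof of the theorem}
Take $\p$, $L$ and the representation from Lemma \ref{flow}, and let $\cV$ and $\sigma$ be as above. By Lemma \ref{rank}, $d(\sigma)=d$.

Choose a discrete valuation ring $\cV'$ of $L(t)$ lying over $\cV$, with residue field $\kappa'$. The algebra $\tA_\zeta\subset A_\zeta[t]$ acts on $L(t)^r$. It is finite over $\tZ$, which acts by scalars from $\cV'$. So it preserves a $\cV'$-lattice. Reducing this lattice modulo the maximal ideal gives a representation of $S_\zeta=\tA_\zeta/t$ of dimension $r$ over $\kappa'$, in which the center acts through \eqref{limit}.

For $\mu\in\sigma\cap\Lambda$ the element $(x^\mu)^l$ acts by a nonzero scalar. We therefore obtain an $r$-dimensional representation of the quantum torus of the lattice $\Lambda\cap\R\sigma$. By \S\ref{toric}, this torus is the tensor product of a commutative algebra and the $d$ tori
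\[
uv=\zeta^{m_i(\sigma)}vu,\qquad i=1,\dots,d .
\]
Over an algebraic closure of $\kappa'$, every irreducible representation of the $i$-th torus has dimension $l/\gcd(l,m_i(\sigma))$. So every composition factor of our representation has dimension equal to the product in \eqref{divides}, and this product divides $r=\dim V$. \qed

\begin{thebibliography}{CKP2}

\bibitem[AGS]{AGS} A. Alekseev, H. Grosse and V. Schomerus,
\textit{Combinatorial quantization of the Hamiltonian Chern-Simons theory I}, Comm. Math. Phys. 172 (1995), 317-358.

\bibitem[BBJ]{BBJ} D. Ben-Zvi, A. Brochier and D. Jordan,
\textit{Integrating quantum groups over surfaces}, J. Topol. 11 (2018), 874-917.

\bibitem[BFR]{BFR} S. Baseilhac, M. Faitg and P. Roche,
\textit{On the structure and representations of quantum graph algebras at roots of unity}, arXiv:2601.08789.

\bibitem[BG]{BG} K. A. Brown and I. Gordon,
\textit{Poisson orders, symplectic reflection algebras and representation theory}, J. Reine Angew. Math. 559 (2003), 193-216.

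\bibitem[BR]{BR} E. Buffenoir and P. Roche,
\textit{Two dimensional lattice gauge theory based on a quantum group}, Comm. Math. Phys. 170 (1995), 669-698.

\bibitem[BZ]{BZ} A. Berenstein and A. Zelevinsky,
\textit{Tensor product multiplicities, canonical bases and totally positive varieties}, Invent. Math. 143 (2001), 77-128.

\bibitem[Ca]{Ca} P. Caldero,
\textit{Toric degenerations of Schubert varieties}, Transform. Groups 7 (2002), 51-60.

\bibitem[CK]{CK} C. De Concini and V. G. Kac,
\textit{Representations of quantum groups at roots of 1}, Progr. Math. 92 (1990), 471-506.

\bibitem[CKP1]{CKP1} C. De Concini, V. G. Kac and C. Procesi,
\textit{Quantum coadjoint action}, J. Amer. Math. Soc. 5 (1992), 151-189.

\bibitem[CKP2]{CKP2} C. De Concini, V. G. Kac and C. Procesi,
\textit{Some remarkable degenerations of quantum groups}, Comm. Math. Phys. 157 (1993), 405-427.

\bibitem[CL]{CL} C. De Concini and V. Lyubashenko,
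\textit{Quantum function algebra at roots of 1}, Adv. Math. 108 (1994), 205-262.

\bibitem[E]{E} P. Etingof,
\textit{A PI degree theorem for quantum deformations}, J. Algebra 466 (2016), 308-313.

\bibitem[FKL]{FKL} C. Frohman, J. Kania-Bartoszynska and T. L\^e,
\textit{Unicity for representations of the Kauffman bracket skein algebra}, Invent. Math. 215 (2019), 609-650.

\bibitem[FR]{FR} V. Fock and A. Rosly,
\textit{Poisson structure on moduli of flat connections on Riemann surfaces and the $r$-matrix}, Amer. Math. Soc. Transl. Ser. 2, 191 (1999), 67-86.

\bibitem[GJS]{GJS} I. Ganev, D. Jordan and P. Safronov,
\textit{The quantum Frobenius for character varieties and multiplicative quiver varieties}, J. Eur. Math. Soc. 27 (2025).

\bibitem[K]{K} K. Kremnizer,
\textit{Proof of the De Concini-Kac-Procesi conjecture}, arXiv:math/0611236.

\bibitem[Li]{Li} P. Littelmann,
\textit{Cones, crystals, and patterns}, Transform. Groups 3 (1998), 145-179.

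\bibitem[Lu]{Lu} G. Lusztig,
\textit{Introduction to quantum groups}, Progr. Math. 110, Birkh\"auser, 1993.

\bibitem[M]{M} C. Manon,
\textit{Newton-Okounkov polyhedra for character varieties and configuration spaces}, Trans. Amer. Math. Soc. 368 (2016), 5979-6003.

\bibitem[MPS]{MPS} M. Matviichuk, B. Pym and T. Schedler,
\textit{Creating quantum projective spaces by deforming $q$-symmetric algebras}, preprint, 2024.

\bibitem[P]{P} A. N. Panov,
\textit{Irreducible representations of quantum solvable algebras at roots of 1}, arXiv:math/0305376.

\bibitem[Pr]{Pr} A. Premet,
\textit{Irreducible representations of Lie algebras of reductive groups and the Kac-Weisfeiler conjecture}, Invent. Math. 121 (1995), 79-117.

\bibitem[PS]{PS} A. Premet and S. Skryabin,
\textit{Representations of restricted Lie algebras and families of associative $\mathcal L$-algebras}, J. Reine Angew. Math. 507 (1999), 189-218.

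\bibitem[S]{S} A. Sevostyanov,
\textit{Q-W-algebras, Zhelobenko operators and a proof of De Concini-Kac-Procesi conjecture}, arXiv:2102.03208.

\bibitem[T]{T} A. Tikaradze,
\textit{An analogue of the Kac-Weisfeiler conjecture}, arXiv:1007.2387.

\end{thebibliography}
\end{document}
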